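\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\allowdisplaybreaks
\def\rn{{\mathbb R^n}}
\def\cS{{\mathcal S}}
\def\cB{{\mathcal B}}
\def\cO{{\mathcal O}}
\def\ez{\epsilon}
\def\ls{\lesssim}
\def\im{\operatorname{Im}}

\begin{document}

\title[Blow-up Sets for the Fractional Dissipative Equation]
{Blow-up Sets for the Semilinear Fractional Dissipative Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the sharp dimension bound for the blow-up set of a nonnegative solution of $(\partial_t+(-\Delta)^\alpha)u=u^p$ in $\rn$. For $1/2\le\alpha<1$, every Sobolev subcritical $p$ and all data in $L^2\cap L^\infty$, this set is either $\rn$, which is impossible if $p>2$, or a compact rectifiable set of finite $(n-1)$-dimensional measure. This is the nonlocal counterpart of a theorem of Vel\'azquez. The dimension bound also holds for type I solutions with any $p>1$, and for $\alpha<1/2$ with subcritical $p$ and analytic data. The main step is a unique continuation theorem which excludes infinitely flat blow-up.
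\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and the main results}\label{s1}

We first fix the equation and then state what is proved about its singularities.

\subsection{The semilinear fractional dissipative equation}
For $n\ge1$, $\alpha\in(0,1)$ and $p>1$, put
$$
\theta:=2\alpha,\quad \beta:=\frac1{p-1},\quad d:=n-\theta\,\frac{p+1}{p-1},\quad
\Lambda:=(-\Delta)^\alpha,\quad P_t:=e^{-t\Lambda}.
$$
Thus $d<0$ means that $p$ is Sobolev subcritical: $(n-2\alpha)p<n+2\alpha$. The kernel of $P_t$ satisfies $K_t(x)\approx t(t^{1/\theta}+|x|)^{-n-\theta}$, where $\ls$ and $\approx$ denote one-sided and two-sided bounds up to constants. The problem
\begin{equation}\label{eq}
\begin{cases}
(\partial_t+\Lambda)u=u^p;\\
u(0,\cdot)=f,\quad 0\le f\in L^2(\rn)\cap L^\infty(\rn),
\end{cases}
\end{equation}
has a unique solution
$$
u=P_tf+S_\alpha(u^p),\qquad S_\alpha F(t,\cdot):=\int_0^tP_{t-s}F(s,\cdot)\,ds,
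$$
which is bounded on compact subintervals of a maximal interval $[0,T)$. We always suppose $T<\infty$, and we study
$$
\begin{cases}
\cB:=\{x\in\rn:\ S_\alpha(u^p)(T,x)=\infty\};\\
\cS:=\{x\in\rn:\ \limsup_{t\to T}(T-t)^\beta u(t,x)>0\}.
\end{cases}
$$
The first is the blow-up set, and the second consists of the points which blow up at the full rate. The solution is of \emph{type I} if $(T-t)^\beta u$ is bounded.

Jiang, Xiao, Yang and Zhai \cite{JXYZ} used a capacity to bound the dimension of the set where $S_\alpha F=\infty$, for $F$ in a given mixed Lebesgue space. In \eqref{eq} the force is produced by the solution, and the size of $\cB$ has to be extracted from the equation itself. Since $((p-1)(T-t))^{-\beta}$ solves the equation and blows up everywhere, this is a problem of unique continuation.

\subsection{Profiles at the blow-up points}
The model for our results is the theory of the local equation.

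\begin{theorem}\label{t11}
Let $\alpha=1$ and $d<0$.

{\rm(i)} \cite{GK1,GK2,GK3} The solution is of type I, and $((p-1)(T-t))^\beta u(t,a)\to1$ at every point $a$ near which $u$ is unbounded.

{\rm(ii)} \cite{V2} The set of these points has locally finite $(n-1)$-dimensional Hausdorff measure.
\end{theorem}

Part (ii) rests on the classification of profiles in \cite{V1}; see also \cite{CM,Za}. Much less has been published for $\alpha<1$. Blow-up was established by Sugitani \cite{Su}. Ferreira and de Pablo \cite{FP} proved the type I bound for $p<1+2\alpha/n$ and for solutions strictly increasing in time. Deng, Sire, Wei and Wu \cite{DSWW} found a Giga--Kohn formula for $\alpha=1/2$, $n\le4$ and part of the subcritical range. Cho and Okamoto \cite[Question 1]{CO} ask whether blow-up remains localized. Monotonicity formulas and space-like unique continuation are available for $(\partial_t-\Delta)^\alpha$, see \cite{SWWY,ABDG}, but that is a different operator. We know of no published analogue of Theorem \ref{t11}(ii) for \eqref{eq}.

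Throughout, one of the following is assumed:
$$
\begin{cases}
{\rm(H1)}\quad 1/2\le\alpha<1\ \text{ and }\ d<0;\\
{\rm(H2)}\quad 1/2\le\alpha<1\ \text{ and $u$ is of type I};\\
{\rm(H3)}\quad 0<\alpha<1/2,\ d<0,\ f>0,\ \text{and $\log f$ extends holomorphically,}\\
\phantom{{\rm(H3)}\quad}\text{with bounded gradient, to a strip $\{|\im z|<h_0\}$.}
\end{cases}
$$
Note that (H1) puts no condition on the solution and (H2) puts none on $p$.

\begin{theorem}\label{t12}
The set $\cS$ is compact and nonempty, and it has a compact subset $\Sigma$ with the following properties.

{\rm(i)} If $d\le0$, then $\Sigma=\emptyset$. If $d>0$, then $\Sigma$ can be covered by $o(r^{-d})$ balls of radius $r$ as $r\to0$.

{\rm(ii)} For every $a\in\cS\setminus\Sigma$ there is a homogeneous polynomial $Q_a\ge0$, $Q_a\not\equiv0$, of even degree $m\ge2$, such that
$$
\lim_{t\to T}\big((p-1)(T-t)\big)^\beta u\big(t,a+(T-t)^{1/m}x\big)=\big(1+Q_a(x)\big)^{-\beta}
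$$
locally uniformly in $x\in\rn$.
\end{theorem}

The essential assertion is that $m$ is always finite.

\subsection{Size of the blow-up set}
Theorem \ref{t12}, together with a uniform version of its proof, leads to our second result.

\begin{theorem}\label{t13}
{\rm(i)} Every compact subset of $\cS\setminus\Sigma$ can be covered by $O(r^{1-n})$ balls of radius $r$ as $r\to0$.

{\rm(ii)} The set $\cS\setminus\Sigma$ lies in countably many Lipschitz hypersurfaces, and $\dim_H\cS\le n-1$.

{\rm(iii)} For all $n\ge2$, $\alpha\in[1/2,1)$ and $p>1$ there is $f\in C_0^\infty(\rn)$ for which {\rm(H2)} holds and $\cS$ contains a sphere.
\end{theorem}

\begin{corollary}\label{c14}
Let $I(t):=\int_\rn u(t,x)(1+|x|^2)^{-(n+\theta)/2}dx$.

{\rm(i)} If $\int_0^TI<\infty$, which is always so for $p>2$, then $\cB=\cS$ and $u$ stays locally bounded outside $\cB$. Hence $\dim_H\cB\le n-1$. If moreover $d\le0$, then $\cB$ has finite $(n-1)$-dimensional Hausdorff measure; for $n=1$ it is a finite set.

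{\rm(ii)} If $\int_0^TI=\infty$, then $\cB=\rn$ and $u(t,x)\to\infty$ for every $x$.
\end{corollary}

Alternative (ii) cannot be removed. Indeed, for $d<0$ Theorem \ref{t12} gives $I(t)\gtrsim(T-t)^{n/2-\beta}$, which is not integrable when $p$ is close to $1$. We make no claim about solutions which are not of type I when $d\ge0$, or about nonanalytic data when $\alpha<1/2$.

The idea of the proof is as follows. The function $\phi=\beta u^{1-p}-(T-t)$ is constant in time for the equation $u'=u^p$. We show that it stays holomorphic in $x$ where $|\phi|\ll T-t$, and that there it changes only by about $(T-t)^2$. This quadratic gain acts as a quasianalyticity condition, in the spirit of \cite{Dy}. It is exploited through a subharmonic weight which loses a factor $1.83<2$ in the exponent.

\section{Basics of the rescaled solution}\label{s2}

This section collects the preparatory facts. We write $\tau=T-t$ and
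$$
w(\tau,x):=((p-1)\tau)^\beta u(T-\tau,x),\qquad \phi:=\tau(w^{1-p}-1).
$$
Then, with $\partial_t=-\partial_\tau$,
\begin{equation}\label{w}
(\partial_t+\Lambda)w=\frac\beta\tau(w^p-w),\qquad P_\tau w(\tau,\cdot)\le1,
\end{equation}
and
\begin{equation}\label{phi}
\partial_t\phi=(1-p)\tau w^{-p}\Big(\partial_tw-\frac\beta\tau(w^p-w)\Big).
\end{equation}
The inequality in \eqref{w} is classical: by Jensen's inequality, $y(s)=P_{t'-s}u(s)(x)$ satisfies $y'\ge y^p$, and it is finite up to any $t'<T$.

Two applications of Duhamel's formula show that a solution bounded on $(-1,0]\times\rn$ is bounded in $C^{\gamma'}(\rn)$ on $(-1/2,0]$, for some $\gamma'\in(\theta,2)$. Hence bounded sequences of solutions have subsequences along which $u$, $\Lambda u$ and $\partial_tu$ converge locally uniformly.

\subsection{Blow-up limits}
The first argument uses one-sided minimization, an idea familiar from mean convex flows \cite{Wh}.

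\begin{proposition}\label{p21}
One has $\int_{T/2}^T\int_\rn(\partial_tu)_-^2\,dxdt<\infty$. If $d<0$, then $u$ is of type I.
\end{proposition}

\begin{proof}
Let
$$
E(v):=\tfrac12\|\Lambda^{1/2}v\|_2^2-\tfrac1{p+1}\|v\|_{p+1}^{p+1},\qquad
e(t):=\inf\{E(v):\ v\in H^\alpha,\ 0\le v\le u(t)\}.
$$
Then $e(t)$ is finite, $u\in C^1((0,T);H^\alpha)$ and $\frac d{dt}E(u)=-\|\partial_tu\|_2^2$. Given $0\le v\le u(t+h)$, put $\xi=(v-u(t))_+\le(u(t+h)-u(t))_+$. With $u=u(t)$ we have
$$
\begin{cases}
E(\min\{v,u\})+E(u+\xi)\le E(v)+E(u);\\
E(u+\xi)\ge E(u)-\int\xi\,\partial_tu\,dx-C\|\xi\|_2^2,
\end{cases}
$$
the first line being the submodularity of the Gagliardo form. Thus
$$
e(t)\le e(t+h)+h\|(\partial_tu)_+\|_2^2+o(h),
$$
locally uniformly in $t$. Summation gives
$$
e(T/2)\le E(u(t))+\int_{T/2}^t\|(\partial_tu)_+\|_2^2=E(u(T/2))-\int_{T/2}^t\|(\partial_tu)_-\|_2^2,
$$
which is the first assertion.

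Suppose that $d<0$ and $u$ is not of type I. The doubling lemma \cite[Lemma 5.1]{PQS} gives $t_j$ such that $r_j^{-\theta}:=\|u(t_j)\|_\infty^{p-1}\to\infty$ and $\|u(t)\|_\infty^{p-1}\le2r_j^{-\theta}$ for $|t-t_j|\le jr_j^\theta$. For suitable $x_j$, a subsequence of $r_j^{\theta\beta}u(t_j+r_j^\theta t,x_j+r_jx)$ converges to a bounded solution $v\not\equiv0$ on $\mathbb R^{1+n}$. This scaling multiplies $\iint(\partial_tu)_-^2$ by $r_j^{-d}\to0$. So $v$ increases to a bounded steady state $v_\infty>0$.

The Jensen bound gives $P_tv_\infty\to0$ as $t\to\infty$, whence $v_\infty=\int_0^\infty P_sv_\infty^p\,ds$. If $n\le\theta$, this integral diverges. If $n>\theta$, then $v_\infty=c|\cdot|^{\theta-n}*v_\infty^p$, an equation with no positive locally bounded solution for $1<p<(n+\theta)/(n-\theta)$ by \cite{Li}.
\end{proof}

So $0\le w\le M$ under each of (H1)--(H3). A \emph{blow-up limit} with centres $x_j$ is a function
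$$
W(\tau,x)=\lim_{j\to\infty} w(\tau_j\tau,x_j+\tau_j^{1/\theta}x),\qquad\tau_j\to0.
$$
It satisfies \eqref{w} for all $\tau>0$. We call it \emph{flat} if it does not depend on $x$; in that case $W\le1$.

Fix $\gamma\in(\theta,\gamma')$, let $\delta_y^2g(x):=g(x+y)+g(x-y)-2g(x)$, and set
$$
N(\tau,x):=\sup_{y\ne0}\big(\tau^{1/\theta}/|y|\big)^\gamma\big(\delta_y^2w(\tau,x)\big)_-.
$$
For $\tau\le T/2$ we have $|\delta_y^2w|\ls\min\{1,(|y|\tau^{-1/\theta})^{\gamma'}\}$. So $N$ is bounded and passes to blow-up limits locally uniformly. Since bounded convex functions are constant, $W(\tau,\cdot)$ is constant exactly when its $N(\tau,\cdot)$ vanishes.

\begin{proposition}\label{p22}
If $W$ is a blow-up limit and $v=((p-1)\tau)^{-\beta}W$ satisfies $\partial_tv\ge0$, then $W$ is flat.
\end{proposition}

\begin{proof}
The class of solutions on $\{\tau>0\}$ with $0\le W\le M$ and $\partial_tv\ge0$ is compact, and invariant under scaling and spatial translations. If $\partial_tv$ vanishes at one point, it vanishes at all earlier times, and then so does $v$. Hence $\partial_tv\ge c\tau^{-\beta-1}$ wherever $W\ge1$.

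Let $\mathcal L=\partial_t+\Lambda-pv^{p-1}$, fix $0<\sigma<\gamma/\theta-1$, and put
$$
H:=\tau^{-\sigma}(\partial_tv+\ez\tau^{-\beta-1})\approx\tau^{-\beta-1-\sigma}.
$$
For small $\ez>0$,
$$
\mathcal LH=\frac\sigma\tau H+\ez(\beta+1)(1-W^{p-1})\tau^{-\beta-2-\sigma}\ge0.
$$
By convexity, $\mathcal L\delta_y^2v\ge0$. Also $|\delta_y^2v|\ls|y|^\gamma\tau^{-\beta-\gamma/\theta}=o(H)$ as $\tau\to\infty$. The comparison principle gives $\delta_y^2v\ge0$.
\end{proof}

\begin{proposition}\label{p23}
Let $G$ be $N$ or $w$. There are $\ez_0,R_0,\tau_0,c>0$ such that, if
\begin{equation}\label{small}
\tau\le\tau_0\quad\text{and}\quad G(\tau,\cdot)\le\ez_0\ \text{ on }B(a,R_0\tau^{1/\theta}),
\end{equation}
then $G(\tau',\cdot)\ls(\tau'/\tau)^c$ on $B(a,\tau^{1/\theta})$ for all $\tau'\le\tau$. For $G=w$ one may take $\tau_0=T$, and the other constants depend only on $n,p,\alpha,M$.
\end{proposition}

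\begin{proof}
The functions $-\tau^{\gamma/\theta}\delta_y^2w$ and $w$ are subsolutions of $\partial_t+\Lambda-V$ with, respectively,
$$
\tau V=(\beta+1)w^{p-1}-\beta-\gamma/\theta\quad\text{and}\quad\tau V=\beta(w^{p-1}-1).
$$
Let $X$ be the stable process started at $x$. The Feynman--Kac formula gives
$$
G(\tau',x)\le\mathbb E\big[e^{\int V}G(\tau,X_{\tau-\tau'})\big],\qquad\tau/2\le\tau'\le\tau.
$$
The process leaves $B(x,\rho\tau^{1/\theta})$ during this time with probability $\ls\rho^{-\theta}$.

Suppose that $G(\tau,\cdot)\le\ez$ on $B(x,3\rho\tau^{1/\theta})$. Since $\tau V\ls1$, we get $G\ls\ez+\rho^{-\theta}$ on $[\tau/2,\tau]\times B(x,2\rho\tau^{1/\theta})$. If $\ez$ and $1/\rho$ are small, it follows that $\tau V\le-c$ on $[\tau/2,\tau]\times B(x,\rho\tau^{1/\theta})$. This is clear for $G=w$. For $G=N$ and small $\tau$ it follows by compactness, because a limit with $N(1,\cdot)=0$ has $W(1,\cdot)\le1$, and $\gamma>\theta$. Using the formula again,
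$$
G(\tau/2,x)\le2^{-c}\ez+C\rho^{-\theta}.
$$
Fix a large $\rho$ and iterate with $\tau_k=2^{-k}\tau$ and $\rho_k=2^{k/(2\theta)}\rho$. The bounds decay geometrically, and the total loss of radius is $\ls\rho\tau^{1/\theta}$.
\end{proof}

Let $\Sigma$ be the set of $a$ for which \eqref{small}, with $G=N$, holds for no $\tau$. Put $Z:=\cS\setminus\Sigma$.

\begin{proposition}\label{p24}
The sets $\Sigma\subset\cS$ are compact, $\cS\ne\emptyset$, and Theorem \ref{t12}{\rm(i)} holds. Outside $\cS$, $w\to0$ locally uniformly. If $A$ is closed and disjoint from $\Sigma$, then all blow-up limits with centres in $A$ are flat, and as $\tau\to0$
\begin{equation}\label{flat}
\begin{cases}
\tau\Lambda w\to0\ \text{ and }\ w\le1+o(1)&\text{uniformly on }A;\\
w\to1&\text{uniformly on }A\cap Z.
\end{cases}
\end{equation}
\end{proposition}

\begin{proof}
For fixed $\tau$, both $w$ and $N$ tend to $0$ at spatial infinity. By Proposition \ref{p23}, $\Sigma$ is compact and $N\to0$ uniformly on a uniform neighbourhood of $A$. This gives flatness and the first line of \eqref{flat}.

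Thus $\tau\partial_tw=\beta(w^p-w)+o(1)$ on $A$. For each $\ez>0$ there is therefore $\tau_\ez$ with the following property: if $\tau<\tau_\ez$, then $w\to0$ uniformly on $\{x\in A:w(\tau,x)<1-\ez\}$. This proves the second line of \eqref{flat}. It also shows that the complement of $\cS\cup\Sigma$ is open, and that $w\to0$ uniformly on its compact subsets and near infinity.

If $w(\tau_j,a)\to0$, the corresponding blow-up limit vanishes for $\tau\ge1$, so $a\notin\Sigma$. Hence $\Sigma\subset\cS$ and $\cS$ is compact. Comparison with $u'=u^p$ gives $\|w(\tau)\|_\infty\ge1$, so $\cS\neq\emptyset$.

Finally, there is $c>0$ such that
$$
\int_{T-r^\theta}^T\int_{B(a,r)}(\partial_tu)_-^2\,dxdt\ge cr^d
$$
for all $a\in\Sigma$ and small $r$. Otherwise, rescaling at radii $r_j/R_j$ with $R_j\to\infty$ slowly, we would obtain a blow-up limit with centres in $\Sigma$ and $\partial_tv\ge0$. It would be flat by Proposition \ref{p22}, contrary to the definition of $\Sigma$. Summing over disjoint balls and using Proposition \ref{p21} gives Theorem \ref{t12}(i).
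\end{proof}

\subsection{Holomorphic extension}\label{s22}
Fix $a\in Z$ and $r_0>0$ with $\overline{B(a,2r_0)}\cap\Sigma=\emptyset$. Below, $b\in Z\cap B(a,r_0)$ and $r\le r_0$, and all estimates are uniform in $b$ and $r$. With $L:=19/20$, define a norm on $\mathbb C^n$ and its balls by
$$
[z]:=|z|+|\im z|/L,\qquad D_r=D_r(b):=\{z:[z-b]<r\}.
$$
Note that $|z|\le[z]\le3|z|$. Let $D_{r,h}:=D_r\cap\{|\im z|<h\}$ for $0<h\le\infty$, and $D_{r,0}:=B(b,r)$. Let $\cO_{r,h}$ consist of the bounded measurable functions on $\rn\cup D_{r,h}$ which, if $h>0$, are holomorphic in $D_{r,h}$. Similar domains and contours are used for the heat equation in \cite{SW}.

\begin{proposition}\label{p25}
There is $c_0\ge0$, positive if $\theta\ge1$, with the following properties. Let $g\in\cO_{r,h}$, $|g|\le1$ and $h'=h+c_0t^{1/\theta}$.

{\rm(i)} $P_tg\in\cO_{r,h'}$. If $|g|\le\ez$ on $D_{r,h}\cup B(b,r+\delta)$, then $|P_tg|\ls\ez+t\delta^{-\theta}$ on $D_{r,h'}$.

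{\rm(ii)} If $h=\infty$, then $|P_tg-g|\ls t\delta^{-\theta}$ on $D_{r-\delta}$.
\end{proposition}

\begin{proof}
Write $P_t=\int_0^\infty e^{s\Delta}\pi_t(ds)$, where $\int e^{-\lambda s}\pi_t(ds)=e^{-t\lambda^\alpha}$. Then
\begin{equation}\label{sub}
\int\min\{1,s\delta^{-2}\}\,\pi_t(ds)\ls\int(1-e^{-s/\delta^2})\,\pi_t(ds)\le t\delta^{-\theta}.
\end{equation}
If $\theta\ge1$, Markov's inequality with $\lambda=1/(4s^2)$ gives $\pi_1((0,s))\le e^{-1/(4s)}$ for $s\le1/2$. If $\theta<1$, take $c_0=0$.

Let $z=x+iy\in D_{r,h'}$. Choose $y_0$ on the segment $[0,y]$ with $x+iy_0\in D_{r,h}$ and $|y-y_0|\le c_0t^{1/\theta}$. Consider the contour
$$
\Gamma(x'):=x'+i\big(1-L|x'-x|/|y_0|\big)_+y_0,\qquad x'\in\rn,
$$
with $\Gamma(x')=x'$ if $y_0=0$. By the triangle inequality, the closed tent between $\rn$ and $\Gamma$ lies in $D_{r,h}$. Cauchy's theorem in the variable $x'\cdot y_0$ lets us compute the entire function $e^{s\Delta}g$ by integrating over $\Gamma$. There
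$$
\operatorname{Re}\sum_j(z_j-\Gamma_j(x'))^2\ge|x-x'|^2-\big(L|x-x'|+c_0t^{1/\theta}\big)^2.
$$
As $L<1$, we obtain
$$
|e^{s\Delta}g(z)|\ls\exp(Cc_0^2t^{2/\theta}/s)\,\big(\ez+e^{-c\delta^2/s}\big).
$$
For small $c_0$ the first factor has bounded $\pi_t$-integral, so $P_tg$ is bounded and holomorphic. If $\delta\ge t^{1/\theta}$, the product of the two exponentials is $\ls\min\{1,s\delta^{-2}\}$. So (i) follows from \eqref{sub}.

If $h=\infty$, take $y_0=y$ to get $|e^{s\Delta}g|\ls1$ on $D_r$. Cauchy's estimates give $|\Delta e^{s\Delta}g|\ls\delta^{-2}$ on $D_{r-\delta}$. Thus $|e^{s\Delta}g-g|\ls\min\{1,s\delta^{-2}\}$ there, and \eqref{sub} yields (ii).
\end{proof}

Fix a small $\eta>0$. Call a time $\tau$ \emph{good for $r$} if $\phi(\tau,\cdot)$ extends holomorphically to $D_r$ with $|\phi|\le\eta\tau$.

\begin{proposition}\label{p26}
The following hold for all sufficiently small times.

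{\rm(i)} If $\tau$ is good for $r$, then throughout $[\tau/2,\tau]$ the function $\phi$ is holomorphic in $D_r$. On $D_{r-\delta}$ it is Lipschitz in time, with $|\partial_\tau\phi|\ls\tau\delta^{-\theta}$.

{\rm(ii)} There is $C$ such that, if $\sigma$ is good for $r$, $\tau\le\sigma$ and
$$
\sup_{D_r}|\phi(\sigma)|+C\sigma^2\delta^{-\theta}\le\eta\tau,
$$
then all times in $[\tau,\sigma]$ are good for $r-\delta$, and $|\phi(\tau)-\phi(\sigma)|\le C\sigma^2\delta^{-\theta}$ on $D_{r-\delta}$.

{\rm(iii)} For each $R$, all sufficiently small $\tau$ are good for $R\tau^{1/\theta}$.
\end{proposition}

\begin{proof}
We begin with a claim. \emph{Let $\ez$ be small and $\tau\le\tau(\ez)$. Suppose that $w(\tau)\in\cO_{r,h}$ and $|w(\tau)-1|\le\ez$ on $D_{r,h}$. Then, for $\tau/2\le\tau'\le\tau$ and $h'=h+c_0(\tau-\tau')\tau^{1/\theta-1}$, one has $w(\tau')\in\cO_{r,h'}$ and $|w(\tau')-1|\le C\ez$ on $D_{r,h'}$.}

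To prove it, rescale to $\tau=1$ and put $g=w-1$ and $\delta=\ez^{-1/\theta}$. Blow-up limits with centres in $B(b,r)$ are flat, so they solve an ordinary differential equation. Hence $|g|\ls\ez$ on $[1/2,1]\times B(b,r+\delta)$.

Regard Duhamel's formula for \eqref{w} as an equation for a function $\tilde g(\tau')\in\cO_{r,h'}$ which is prescribed to equal $g$ on $\rn\setminus B(b,r)$. The nonlinearity is holomorphic and Lipschitz for $|\tilde g|\le1/2$, and it vanishes at $0$. By Proposition \ref{p25}(i), the initial and exterior values contribute $O(\ez)$. The remaining part is a Volterra operator which is Lipschitz in the supremum norms on $D_{r,h'}$. So Picard iteration converges to a solution with $|\tilde g|\ls\ez$. Gronwall's inequality gives $\tilde g=g$ on $B(b,r)$, and the claim follows.

(i) Apply the claim with $h=\infty$ and $\ez\approx\eta$. Duhamel's formula on short intervals and Proposition \ref{p25}(ii) give
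$$
|\partial_tw-\beta\tau^{-1}(w^p-w)|\ls\delta^{-\theta}\quad\text{on }D_{r-\delta}.
$$
Now use \eqref{phi}.

(ii) Apply (i) successively at the times $2^{-k}\sigma$ with $\delta_k=2^{-k/2}\delta/4$. Then $\sum\delta_k<\delta$ and $\sum4^{-k}\sigma^2\delta_k^{-\theta}\ls\sigma^2\delta^{-\theta}$. So goodness persists down to $\tau$.

(iii) By Proposition \ref{p24}, all blow-up limits with centres in $Z\cap B(a,r_0)$ equal $1$. Let $\theta\ge1$, and fix $k$ with $c_02^{k/\theta}\ge2R$. Start at the time $2^k\tau$ with $h=0$, $r=R\tau^{1/\theta}$ and a sufficiently small $\ez$, and apply the claim $k$ times.

If $\theta<1$, we use (H3). Fix $\sigma>0$ with $1+\beta\sigma<1/\theta$, and $\ez\in(0,1)$ with $|(1+\xi)^p-1|\le(p+\sigma)|\xi|$ for $|\xi|\le\ez$. Let $A$ solve $A'=(p-1+\sigma)\|u\|_\infty^{p-1}A$, with $A(0)$ large. The iterates $u_0=P_tf$, $u_{k+1}=P_tf+S_\alpha(u_k^p)$ increase to $u$, and
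$$
(\partial_t+\Lambda)(Au_{k+1})\ge(p+\sigma)Au_k^p.
$$
By induction they are holomorphic for $A(t)|y|<\ez$, with
$$
|u_k(t,x+iy)-u_k(t,x)|\le A(t)|y|u_k(t,x).
$$
By Vitali's theorem, the same holds for $u$. Since $\Sigma=\emptyset$, \eqref{flat} gives $A=o(\tau^{-1/\theta})$, and (iii) follows.
\end{proof}

\subsection{A subharmonic weight}
For $z\in D_R(0)\setminus\{0\}$, let $s(z):=\ln(R/[z])$. The function $s^{100}$ has a concave crease along $\rn$. We round it off at the price of a factor smaller than $2$.

\begin{proposition}\label{p27}
There are constants $\delta_0>0$ and $c_1\in(0,10^{-3})$, and a function $q$ which is nondecreasing in $R$, such that
$$
\begin{cases}
s^{100}/1.83\le q\le s^{100};\\
0.99\le s(e^\zeta z)^{100}/s(z)^{100}\le1.01\quad\text{for }\zeta\in\mathbb C,\ |\zeta|\le\delta_0s(z);\\
\text{the mean of $q(e^\zeta z)$ over $|\zeta|=\delta_0s(z)$ is at least $(1+2c_1)q(z)$.}
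\end{cases}
$$
\end{proposition}

\begin{proof}
Write $s=\ell-k$, where $\ell=\ln(R/|z|)$, $k=\ln(1+\varsigma/L)$ and $\varsigma=|\im z|/|z|$. With $\ez=0.012$, put
$$
g:=s-\frac{(\ez\ell-k)_+^2}{2\ez\ell},\qquad q:=g^{100}.
$$
Since $(\ez\ell-k)_+\le\ez s\le\ez\ell$, we have $0.994s\le g\le s$. Also $0.994^{-100}<1.83$.

Now evaluate these functions at $e^\zeta z$, with $\zeta=\xi+i\varphi$. Then $\ell$ is a constant minus $\xi$, while $k$ depends only on $\varphi$, and
$$
\varsigma^2=\tfrac12\Big(1-|z|^{-2}\operatorname{Re}\big(e^{2i\varphi}\textstyle\sum_jz_j^2\big)\Big).
$$
So $|\varsigma'|\le1$ and $(\varsigma^2)''\le2$. As a function of $\varsigma^2$, $k^2$ is increasing and concave with slope at most $L^{-2}$. Hence $(k^2)''\le2L^{-2}$, and $kk''\le L^{-2}$ where $k>0$.

The function $g$ is locally $C^{1,1}$ in $\zeta$. It equals $\ell-k$ if $k\ge\ez\ell$, and $(1-\ez/2)\ell-k^2/(2\ez\ell)$ otherwise. In both regions,
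$$
\partial_\ell g\ge0.994,\qquad\Delta_\zeta g\ge-\frac1\ell\Big(\frac1{\ez L^2}+\ez\Big)\ge-\frac{92.4}\ell.
$$
In particular $q$ increases with $R$. Since $0<g\le\ell$ and $99\cdot0.994^2>97.8$,
$$
\Delta_\zeta q=100g^{98}\big(99|\nabla_\zeta g|^2+g\Delta_\zeta g\big)\ge g^{98}\ge q/s^2.
$$
Finally, $s$ is $3$-Lipschitz in $\zeta$. This gives the second property for small $\delta_0$, and Green's formula gives the third.
\end{proof}

\section{Proofs of Theorems \ref{t12}--\ref{t13} and Corollary \ref{c14}}\label{s3}

We keep the conventions of Subsection \ref{s22}.

\subsection{Proof of Theorem \ref{t12}}
By Proposition \ref{p24}, only (ii) remains.

\smallskip
{\it Step 1: a discrete system.} For small $\rho$, let
$$
\mathfrak t_b(\rho):=\inf\{\sigma>0:\ \text{all times in $[\sigma,\rho^\theta]$ are good for $\rho$}\}.
$$
By Proposition \ref{p26}, $\mathfrak t_b(\rho)=o(\rho^\theta)$, and $\mathfrak t_b(\rho)$ is itself good if it is positive. Put $\kappa=1/10$. For small $\rho$,
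\begin{equation}\label{mono}
D_{\rho'}(b')\subset D_\rho(b)\ \ \&\ \ \rho'\ge\kappa\rho\quad\Longrightarrow\quad\mathfrak t_{b'}(\rho')\le\mathfrak t_b(\rho).
\end{equation}
For large $i$, define
$$
\rho_i:=\kappa^i,\quad t_i:=\mathfrak t_b(\rho_i),\quad\ez_i:=t_i\rho_i^{-\theta},\quad\psi_i(z):=\phi(t_i,b+\rho_{i+1}z),
$$
with $\psi_i=0$ if $t_i=0$. Then $t_i$ is nonincreasing and $\ez_i\to0$.

Let $\psi^j$ be the homogeneous Taylor component of degree $j$ of $\psi$, and put $\|\psi\|:=\sup_j\sup_{|z|\le1}|\psi^j|$. Thus $\frac12\sup_{|z|\le1/2}|\psi|\le\|\psi\|\le\sup_{|z|\le1}|\psi|$. We have
\begin{equation}\label{sys}
\begin{cases}
\|\psi_i\|\le t_i;\\
\|\psi_{i+1}-\psi_i(\kappa\,\cdot)\|\ls\ez_it_i;\\
t_{i+2}\ls\|\psi_i\|+\ez_it_i.
\end{cases}
\end{equation}
The first line is goodness. The second is Proposition \ref{p26}(i) on $[t_{i+1},t_i]$, with $r=2\delta=\rho_{i+1}$. The third is Proposition \ref{p26}(ii) with $\sigma=t_i$ and $r=2\delta=\rho_{i+1}/2$.

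By \eqref{flat}, $\psi_i(0)=o(t_i)$ and $\psi_i\ge-o(t_i)$ at real points. Together with $\|\psi_i\|\le t_i$, this forces $\|\psi_i^1\|=o(t_i)$. For fixed $J$, \eqref{sys} then gives
$$
t_{i+J+2}\le(C\kappa^{2J}+o(1))t_i.
$$
As $\theta<2$, a large $J$ yields $\ez_{i+J+2}\le\ez_i/2$. So, for all large $i$,
\begin{equation}\label{geo}
\ez_l\ls2^{-c(l-i)}\ez_i,\qquad l\ge i.
\end{equation}

\smallskip
{\it Step 2: points of finite order.} Let $\mu_0$ be a small constant. Suppose that, for some large $i$ and some $0<\mu\le\mu_0$,
\begin{equation}\label{fin}
t_{i+3}\ge\mu t_i>0\quad\text{and}\quad\ez_i\le\mu^{10}.
\end{equation}
Let $j_l$ be the least $j$ with $\|\psi_l^j\|=\|\psi_l\|$. We claim that for $l>i$ the sequence $j_l$ is nonincreasing and
\begin{equation}\label{ind}
\kappa^{j_l}\ge\mu^2,\qquad0<t_l\le\mu^{-5}\|\psi_l\|.
\end{equation}

The third line of \eqref{sys} gives $\|\psi_{i+1}\|\gtrsim\mu t_i$, and the first two then give $\kappa^{j_{i+1}}\gtrsim\mu$. So \eqref{ind} holds for $l=i+1$. If it holds up to $l$, then
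\begin{equation}\label{err}
\|\psi_{l+1}-\psi_l(\kappa\,\cdot)\|\le e_l\kappa^{j_l}\|\psi_l\|,\qquad e_l:=C\mu^{-7}\ez_l.
\end{equation}
By \eqref{geo}, $\sum_{l>i}e_l\ls\mu^{-7}\ez_i\le\mu^3$. In units of $\kappa^{j_l}\|\psi_l\|$, the component of $\psi_{l+1}$ of degree $j_l$ is at least $1-e_l$, and each higher one is at most $\kappa+e_l$. Hence $j_{l+1}\le j_l$ and $\|\psi_{l+1}\|\ge\mu^2\|\psi_l\|/2$. If $l=i+1$, then $t_{l+1}\le t_i\ls\mu^{-3}\|\psi_{l+1}\|$. Otherwise $t_{l+1}\ls\|\psi_{l-1}\|\ls\mu^{-4}\|\psi_{l+1}\|$. This proves the claim.

Let $[l_0,l_1]$ be a maximal interval of indices $l>i$ on which $j_l$ has a constant value $m$; here $l_1=\infty$ is allowed. Put
$$
\tilde\psi_l:=\kappa^{-m(l-l_0)}\psi_l/\|\psi_{l_0}\|,\qquad Q:=\tilde\psi_{l_0}^m,
$$
so that $\|Q\|=1$. By \eqref{err},
$$
\tilde\psi_{l+1}^j=\kappa^{j-m}\tilde\psi_l^j+O\big(e_l\|\tilde\psi_l^m\|\big).
$$
Sum this for $j=m$, iterate it forward for $j>m$, and iterate it backward for $j<m$. The result is
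\begin{equation}\label{block}
\|\tilde\psi_l-Q\|\ls\kappa^{l-l_0}+\kappa^{l_1-l}+\mu^{-7}\ez_i,\qquad l_0\le l\le l_1.
\end{equation}

On the last interval, the same recursion shows that $\rho_{l+1}^{-m}\psi_l$ converges to a homogeneous polynomial $Q_b\not\equiv0$ of degree $m$. By \eqref{sys} and \eqref{ind}, $t_l\approx\rho_l^m$. We say that $b$ has \emph{finite order} if this last relation holds for some $m$. Conversely, finite order implies \eqref{fin} for a fixed $\mu$ and all large $i$. Since $\ez_l\to0$, we have $m>0$. By \eqref{flat}, $Q_b\ge0$ on $\rn$, so $m$ is even.

Given $R$ and a small $\tau$, take the largest $l$ with $\tau\le t_l$ and $R\tau^{1/m}\le\rho_{l+1}/2$. Then $t_l\approx\tau$ and
$$
\phi(t_l,b+\tau^{1/m}x)=\tau\big(Q_b(x)+o(1)\big),\qquad|x|\le R.
$$
By \eqref{phi} and \eqref{flat}, $\partial_\tau\phi=o(1)$ at real points as long as $\phi/\tau$ stays bounded. So $\phi$ changes by $o(\tau)$ on $[\tau,t_l]$. As $w=(1+\phi/\tau)^{-\beta}$, assertion (ii) holds at every point of finite order. By \eqref{flat}, such a point is not interior to $Z$.

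Finite order is also an open condition in $Z$. If $a$ has finite order, fix $\mu\le\mu_0$ with $\mathfrak t_a(\rho_{i+4})\ge\mu\mathfrak t_a(\rho_{i-1})$ for all large $i$. Then \eqref{mono} shows that, for every large $i$,
\begin{equation}\label{open}
\text{\eqref{fin} holds with this $\mu$ for all $b\in Z\cap B(a,\rho_{i+4})$.}
\end{equation}

\smallskip
{\it Step 3: every other point is interior to $Z$.} Suppose that $b=0$ does not have finite order. Then \eqref{fin} fails for $\mu=\ez_i^{1/10}$, so $\ez_{i+3}\ls\ez_i^{1.1}$ for all large $i$. Hence, for some $\nu>0$ and all small $\rho$,
\begin{equation}\label{exp}
\mathfrak t_0(\rho)\le\exp(-\rho^{-\nu}).
\end{equation}

Let $s$ and $q$ be as in Proposition \ref{p27}, with value $\infty$ at $0$. For $\lambda,A>0$, put
$$
\Omega_\tau^A:=\{z\in D_R:\ \lambda s(z)^{100}>A|\ln\tau|\}.
$$
This is the ball $D_r$ with $r=R\exp(-(A|\ln\tau|/\lambda)^{1/100})$. Consider the statement
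$$
\mathbf H(R,\lambda):\quad
\begin{cases}
\text{for all $0<\tau\le e^{-\sqrt\lambda}$, $\phi(\tau,\cdot)$ is holomorphic in $\Omega_\tau^{1.85}$,}\\
\text{and there }|\phi(\tau,z)|\le e^{-\lambda q(z)}+\tau^{1.99}.
\end{cases}
$$

We first check that $\mathbf H(\lambda^{-2/\nu},\lambda)$ holds for large $\lambda$. By \eqref{exp}, every small $\tau$ is good for $|\ln\tau|^{-1/\nu}$. For $z\ne0$, put $\tau_z=\exp(-(2[z])^{-\nu})$. Integrating Proposition \ref{p26}(i), we find
$$
|\phi(\tau,z)|\le\tau_z+\tau^{1.99}\quad\text{for all small }\tau\ge\tau_z.
$$
For $R=\lambda^{-2/\nu}$ we have $(2[z])^{-\nu}=2^{-\nu}\lambda^2e^{\nu s}\ge\lambda s^{100}$. So $\tau_z\le e^{-\lambda q}$, and $\tau_z<\tau$ on $\Omega_\tau^{1.85}$, as required. Here and below, the origin is covered by continuity.

Next we show that, if $\lambda$ is large and $\lambda^{-3/\nu}\le R\le r_0$, then
\begin{equation}\label{step}
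\mathbf H(R,\lambda)\Longrightarrow\mathbf H(R',\lambda'),\quad\text{where}\quad
\begin{cases}
\lambda':=(1+c_1)\lambda;\\
R':=R\exp\big(-(4/\sqrt\lambda)^{1/100}\big).
\end{cases}
\end{equation}

Let $|\ln\tau|\ge\sqrt\lambda$. For distinct $A,A'\in\{1.85,1.86,1.9,1.905\}$, the radii of $\Omega_\tau^A$ and $\Omega_\tau^{A'}$ differ by at least
$$
c|\ln\tau|^{-6/\nu-1/100}\exp\big(-(2|\ln\tau|)^{1/100}\big)\ge\tau^{0.001}.
$$
On $\Omega_\tau^{1.85}$ we have $e^{-\lambda q}\le\tau^{1.85/1.83}$, so $\tau$ is good for this ball. Proposition \ref{p26}(i) gives
\begin{equation}\label{dt}
|\partial_\tau\phi|\le\tau^{0.995}\quad\text{on }\Omega_\tau^{1.86}.
\end{equation}

Take $0\ne z\in\Omega_\tau^{1.9}$, and define $\sigma_z<\tau$ by $\lambda s(z)^{100}=1.9|\ln\sigma_z|$. At the points $e^\zeta z$ with $|\zeta|\le\delta_0s(z)$, the ratio $\lambda s^{100}/|\ln\sigma_z|$ lies in $[1.88,1.92]$. So these points belong to $\Omega_{\sigma_z}^{1.85}$, and $|\phi(\sigma_z,\cdot)|\le2e^{-\lambda q}$ at them. The function $\zeta\mapsto\ln|\phi(\sigma_z,e^\zeta z)|$ is subharmonic. Proposition \ref{p27} therefore improves the bound at the centre to $2e^{-(1+2c_1)\lambda q(z)}$. Integrating \eqref{dt} over $[\sigma_z,\tau]$, we get
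\begin{equation}\label{gain}
|\phi(\tau,z)|\le2e^{-(1+2c_1)\lambda q(z)}+\tau^{1.995}\quad\text{on }\Omega_\tau^{1.9}.
\end{equation}

Let $q'\le q$ and $\Omega'_\tau$ be the weight and the domain in $\mathbf H(R',\lambda')$. Since $D_{R'}=\{\lambda s^{100}>4\sqrt\lambda\}$, we have
\begin{equation}\label{abs}
4e^{-(1+2c_1)\lambda q}\le e^{-\lambda'q'}\quad\text{on }D_{R'}.
\end{equation}

{\it Case 1: $|\ln\tau|\le2\sqrt\lambda$.} Then $\Omega'_\tau\subset D_{R'}\subset\Omega_\tau^{1.9}$, and \eqref{gain}--\eqref{abs} suffice.

{\it Case 2: $|\ln\tau|>2\sqrt\lambda$.} Put $\sigma=\tau^{0.97}\le e^{-\sqrt\lambda}$. Since $1.85/(1+c_1)>0.97\cdot1.905$, we have $\Omega'_\tau\subset\Omega_\sigma^{1.905}$. On $\Omega_\sigma^{1.9}$,
$$
|\phi(\sigma,\cdot)|\le2\sigma^{1.9/1.83}\le2\tau^{1.007}.
$$
By Proposition \ref{p26}(ii), $\phi(\tau,\cdot)$ is holomorphic in $\Omega_\sigma^{1.905}$, and there
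$$
|\phi(\tau,\cdot)-\phi(\sigma,\cdot)|\le\sigma^{1.995}\le\tau^{1.93}.
$$
Let $z\in\Omega'_\tau$. If $z\in\Omega_\tau^{1.9}$, use \eqref{gain}--\eqref{abs} again. If not, then $\lambda q(z)\le1.9|\ln\tau|$, so $\tau^{1.93}\le e^{-(1+2c_1)\lambda q(z)}$. Now \eqref{gain} at the time $\sigma$ gives $|\phi(\tau,z)|\le4e^{-(1+2c_1)\lambda q(z)}$, and \eqref{abs} applies. This proves \eqref{step}.

Iterate \eqref{step}, starting from a large $\lambda_0$ and $R_0=\lambda_0^{-2/\nu}$. The $\lambda_j$ grow geometrically, so $\sum_j(4/\sqrt{\lambda_j})^{1/100}\le1$. Hence $R_j\ge R_0/e\ge\lambda_j^{-3/\nu}$, and the iteration never stops. At the times $\tau=e^{-\sqrt{\lambda_j}}\to0$ we obtain $|\phi|\le2\tau^{1.01}$ on $D_{R_{j+1}}\supset D_{R_0/e}$. Therefore $B(0,R_0/e)\subset Z$.

\smallskip
{\it Step 4: conclusion.} Let $Z_\infty$ be the set of points of $Z$ which do not have finite order. By Steps 2--3, $Z_\infty$ is the interior of $Z$. By \eqref{open} it is closed in $Z$, and hence in $\rn\setminus\Sigma$. Either $\Sigma=\emptyset$, or $\theta\ge1$ and $\dim_H\Sigma\le d<n-1$. In both cases $\rn\setminus\Sigma$ is connected and unbounded. Since $Z$ is bounded, $Z_\infty=\emptyset$. \qed

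\subsection{Proof of Theorem \ref{t13}}
(i) We count scales, in the spirit of \cite{NV}. Fix $a\in Z$ and $\mu$ as in \eqref{open}. Let $J$ be the largest integer with $\kappa^J\ge\mu^2$.

By compactness, there are $c_2>0$ and a finite set $\mathcal E$ of unit vectors with the following property. Given at most $J+1$ homogeneous polynomials of norm $1$ and degree at most $J$, there is $e\in\mathcal E$ such that each of them has modulus at least $c_2$ at all unit vectors of the double cone
$$
\mathcal C_e:=\{x\in\rn:\ \operatorname{dist}(x,\mathbb Re)<c_2|x|\}.
$$

Take $i$ large and $b\in Z\cap B(a,\rho_{i+4})$. By \eqref{ind}, the indices $l>i$ split into at most $J+1$ intervals as in \eqref{block}. Choose $e$ for their polynomials, and let $Z_e$ be the set of all $b$ with this choice. By \eqref{block} and \eqref{ind}, there are $K$ and $c_3>0$, independent of $b$ and $i$, such that for all but $K$ of the indices $l>i$,
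$$
|\phi(t_l,b+x)|\ge c_3t_l\quad\text{if }x\in\mathcal C_e\text{ and }|x|\in I_l:=(\rho_{l+2}/2,\rho_{l+1}/2].
$$
For large $i$, \eqref{flat} shows that such points $b+x$ are not in $Z$. So the distances from $b\in Z_e$ to the points of $Z_e\cap(b+\mathcal C_e)$ lie in at most $K$ of the intervals $I_l$.

A finite set $Y$ in which the distances from each point to the others lie in at most $K$ intervals $I_l$ has at most $C_n^K$ points. To see this, split $Y$ into $C_n$ parts of diameter less than $\kappa\operatorname{diam}Y/2$. Each point is at distance at least $\operatorname{diam}Y/2$ from some other point. Within its own part it therefore meets at most $K-1$ intervals, and induction applies.

Now cover $B(a,\rho_{i+4})$ by $O(r^{1-n})$ tubes parallel to $e$, with cross-sections of diameter less than $c_2r$. Two points of one tube at distance at least $r$ differ by an element of $\mathcal C_e$. So an $r$-separated subset of $Z_e$ has at most $C_n^K$ points in each tube. Summing over the tubes and over $e\in\mathcal E$, and using compactness, we obtain (i).

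(ii) Each $b\in Z_e$ has a neighbourhood in which $b+\mathcal C_e$ misses $Z_e$. So $Z_e$ is a countable union of sets in which no two points differ by an element of $\mathcal C_e$. Each such set lies in a Lipschitz graph over $e^\perp$. As $\Sigma$ is empty or has dimension less than $n-1$, (ii) follows.

(iii) Let $0\le\chi\in C_0^\infty(\rn)$ be radial, nonzero, and equal to $0$ on $B(0,1)$. Since $\Lambda\chi<0$ wherever $\chi=0$, the function $\chi$ has a positive lower bound on the compact set $\{\Lambda\chi\ge0\}$. So $f=\lambda\chi$ satisfies $\Lambda f\le f^p/2$ for large $\lambda$.

We argue as in \cite{FM,FP}. Because $\Lambda(u^p)\le pu^{p-1}\Lambda u$, the function $\partial_tu-u^p/2$ is a supersolution of the linearized equation, and so it stays nonnegative. Integration gives $w\le2^\beta$ and $T\ls\lambda^{1-p}$. For large $\lambda$, Proposition \ref{p23} with $G=w$ and $\tau=T$ shows that $0\notin\cS$. Being nonempty and rotation invariant, $\cS$ contains a sphere. \qed

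\subsection{Proof of Corollary \ref{c14}}
Put $\omega(x)=(1+|x|^2)^{-(n+\theta)/2}$, and note that
\begin{equation}\label{lim}
P_{T-t}u(t)\ \uparrow\ P_Tf+S_\alpha(u^p)(T,\cdot)\quad\text{as }t\to T.
\end{equation}
If $a\in\cS$, equicontinuity of the rescaled solutions gives $\limsup_{\tau\to0}P_\tau w(\tau,\cdot)(a)>0$. So $\cS\subset\cB$.

(i) If $p>2$, then $I\ls\tau^{-\beta}$ is integrable. Assume now that $\int_0^TI<\infty$, and let $x_0\notin\cS$. By Propositions \ref{p23}--\ref{p24}, $w\ls\tau^c$ on some ball $B=B(x_0,3\delta)$. Hence $V(t)=\sup_Bu(t,\cdot)^{p-1}$ is integrable, and $\hat u=u\exp(-\int_0^tV)$ satisfies $(\partial_t+\Lambda)\hat u\le0$ in $B$.

Take $0\le\chi\in C_0^\infty(B)$ equal to $1$ on $B(x_0,2\delta)$. For $x\in B(x_0,\delta)$, write $k=K_{t-s}(x-\cdot)$. Then
$$
\frac d{ds}\int\hat u\chi k\,dy\le\int\hat u\big(\Lambda((1-\chi)k)-(1-\chi)\Lambda k\big)dy\ls I(s),
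$$
because $k$, $\nabla k$, $\nabla^2k$ and $\Lambda k$ are $O(\omega)$ on the support of $1-\chi$. So $u$ is bounded on $[0,T)\times B(x_0,\delta)$. It follows that $P_{T-t}u(t)(x_0)\ls1+(T-t)I(t)$, which is bounded along some sequence $t\to T$. By \eqref{lim}, $x_0\notin\cB$. Thus $\cB=\cS$, and the remaining assertions follow from Theorems \ref{t12}--\ref{t13}.

(ii) Since $|\Lambda\omega|\ls\omega$, we have $I(t)\ls1+\int_0^t\int u^p\omega\,dyds$. For fixed $x$, also $K_{t-s}(x-y)\gtrsim(t-s)\omega(y)$. Therefore
$$
\int_0^tI\ls1+\int_0^t(t-s)\int u^p\omega\,dyds\ls1+S_\alpha(u^p)(t,x),\qquad t\le T,
$$
which gives both assertions. \qed

\begin{thebibliography}{99}

\bibitem{ABDG} V. Arya, A. Banerjee, D. Danielli and N. Garofalo, Space-like strong unique continuation for some fractional parabolic equations, arXiv:2203.07428.

\bibitem{CM} X.-Y. Chen and H. Matano, Convergence, asymptotic periodicity, and finite-point blow-up in one-dimensional semilinear heat equations, J. Differential Equations 78 (1989).

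\bibitem{CO} C.-H. Cho and H. Okamoto, A discretization for the nonlinear parabolic evolution equation of fractional order in space, arXiv:2603.28155.

\bibitem{DSWW} B. Deng, Y. Sire, J. Wei and K. Wu, Classification of blow-ups and monotonicity formula for half Laplacian nonlinear heat equation, arXiv:2002.01138.

\bibitem{Dy} E. M. Dyn'kin, The pseudoanalytic extension, J. Anal. Math. 60 (1993).

\bibitem{FP} R. Ferreira and A. de Pablo, Blow-up rates for a fractional heat equation, Proc. Amer. Math. Soc. 149 (2021).

\bibitem{FM} A. Friedman and B. McLeod, Blow-up of positive solutions of semilinear heat equations, Indiana Univ. Math. J. 34 (1985).

\bibitem{GK1} Y. Giga and R. V. Kohn, Asymptotically self-similar blow-up of semilinear heat equations, Comm. Pure Appl. Math. 38 (1985).

\bibitem{GK2} Y. Giga and R. V. Kohn, Characterizing blowup using similarity variables, Indiana Univ. Math. J. 36 (1987).

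\bibitem{GK3} Y. Giga and R. V. Kohn, Nondegeneracy of blowup for semilinear heat equations, Comm. Pure Appl. Math. 42 (1989).

\bibitem{JXYZ} R. Jiang, J. Xiao, D. Yang and Z. Zhai, Regularity and capacity for the fractional dissipative operator, arXiv:1212.0744.

\bibitem{Li} Y. Y. Li, Remark on some conformally invariant integral equations: the method of moving spheres, J. Eur. Math. Soc. 6 (2004).

\bibitem{NV} A. Naber and D. Valtorta, Volume estimates on the critical sets of solutions to elliptic PDEs, Comm. Pure Appl. Math. 70 (2017).

\bibitem{PQS} P. Pol\'a\v cik, P. Quittner and Ph. Souplet, Singularity and decay estimates in superlinear problems via Liouville-type theorems, I, Duke Math. J. 139 (2007).

\bibitem{SWWY} Y. Sire, J. Wei, K. Wu and Z. Ye, Giga--Kohn-type results for the fully fractional heat equation, arXiv:2607.16785.

\bibitem{SW} A. Strohmaier and A. Waters, Analytic properties of heat equation solutions and reachable sets, Math. Z. 302 (2022).

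\bibitem{Su} S. Sugitani, On nonexistence of global solutions for some nonlinear integral equations, Osaka J. Math. 12 (1975).

\bibitem{V1} J. J. L. Vel\'azquez, Classification of singularities for blowing up solutions in higher dimensions, Trans. Amer. Math. Soc. 338 (1993).

\bibitem{V2} J. J. L. Vel\'azquez, Estimates on the $(n-1)$-dimensional Hausdorff measure of the blow-up set for a semilinear heat equation, Indiana Univ. Math. J. 42 (1993).

\bibitem{Wh} B. White, The size of the singular set in mean curvature flow of mean-convex sets, J. Amer. Math. Soc. 13 (2000).

\bibitem{Za} H. Zaag, On the regularity of the blow-up set for semilinear heat equations, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 19 (2002).

\end{thebibliography}

\end{document}
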